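\documentclass[oneside,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{situ}[equation]{Situation}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcounter{steps}
\newcommand{\step}{\par\medskip\stepcounter{steps}\noindent\textsc{Step \arabic{steps}.} }
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\newcommand{\X}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
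\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fM}{\mathfrak M}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\bU}{\mathbf U}
\newcommand{\bG}{\mathbf G}
\newcommand{\bC}{\mathbf C}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bDT}{\mathbf{DT}}
\newcommand{\cc}{\mathsf c}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\ul}{\underline}

\begin{document}
\title[The refined crepant resolution conjecture]{On the Crepant Resolution Conjecture for Refined Donaldson--Thomas Invariants of Every Positive Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

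\begin{abstract}
We prove a crepant resolution formula for the refined Donaldson--Thomas invariants of torsion-free sheaves on a projective Calabi--Yau orbifold of dimension three. It holds in every positive rank, allows strictly semistable sheaves, and does not need the hard Lefschetz condition. When that condition holds, the formula says that the reduced series of the orbifold and of its resolution are expansions of one rational function. Taking Euler characteristics in rank one recovers the theorem of Beentjes, Calabrese and Rennemo.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The \emph{crepant resolution conjecture} of Bryan, Cadman and Young \cite{BCY} compares numerical counts of curves on an orbifold and on a resolution of its coarse space. We extend it to refined counts of sheaves of any positive rank, and prove the extension.

Let $\X$ be a projective Calabi--Yau orbifold of dimension three, with coarse space $X$. The McKay correspondence \cite{BKR,CT} provides a crepant resolution $f\colon Y\to X$ and inverse equivalences
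\[ \Phi\colon D(Y)\rightleftarrows D(\X)\,\colon\!\Psi . \]
The orbifold is \emph{hard Lefschetz} if the fibres of $f$ have dimension at most one. In this case \cite{BCY} predicts two identities between Donaldson--Thomas (DT) series.
\begin{align}
\tag{C1}\label{C1} \frac{DT_{\mathrm{mr}}(\X)}{DT_0(\X)}&=\frac{DT(Y)}{DT_{\exc}(Y)}\\
\tag{C2}\label{C2} DT_0(\X)&=\frac{DT_{\exc}(Y)\,DT^\vee_{\exc}(Y)}{DT_0(Y)}
\end{align}
The subscript $0$ selects points and $\exc$ selects subschemes contracted to points by $f$. The subscript $\mathrm{mr}$ selects the multi-regular classes, those coming from curves on $Y$. The superscript $\vee$ changes the sign of the curve class.

Calabrese \cite{Cal} identified $\Psi(\Coh\X)$ with the category $\Per(Y/X)$ of perverse coherent sheaves, and deduced \eqref{C2} together with a variant of \eqref{C1} for ``partial'' invariants. Ross \cite{Ross} treated toric orbifolds with $A$-singularities. Beentjes, Calabrese and Rennemo \cite{BCR}, building on \cite{BS}, then proved \eqref{C1} as an equality of rational functions, and showed that it can fail as an equality of series. Outside the hard Lefschetz case, Toda \cite{TodaP2} compared stable pairs when $f$ contracts a projective plane. Related refined results concern point classes on local models \cite{Moz}, and the DT/PT correspondence and flops \cite{Jiang,Chang}.

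The theorem of \cite{BCR} is about Euler characteristics, in rank one, for multi-regular classes, on hard Lefschetz orbifolds. We remove these four restrictions at once.

To state the result, identify the numerical K-groups of $Y$ and $\X$ and call them $N$. Let $N_0\subset N$ be spanned by the zero-dimensional sheaves on $\X$. A torsion-free sheaf on $\X$ or on $Y$ agrees, away from a curve in $X$, with a unique reflexive sheaf on $X$, its \emph{hull}. Fix a constructible set $\cS$ of reflexive sheaves on $X$ of rank $r>0$, with maximal slope bounded above. Let $\cN_\X$ and $\cN_Y$ be the sets of torsion-free sheaves with hull in $\cS$. The choice $\cS=\{\cO_X\}$ gives curve counting. If $\cS$ consists of the slope (semi)stable sheaves of a given rank and degree, then so do $\cN_\X$ and $\cN_Y$, for the polarisation pulled back from $X$. The refined DT series is
\[ \bDT(\X)=(\LL^{1/2}-\LL^{-1/2})\sum_{\alpha\in N}\big[H_c^\bullet(\cN_{\X,\alpha},\varphi)\big]\,q^{-\alpha}, \]
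and likewise for $Y$. Here $\varphi$ is the sheaf of vanishing cycles on the moduli stack, formed with the same orientation data on both sides. The coefficients are classes of monodromic mixed Hodge structures, or of monodromic Nori motives. For $\beta\in N/N_0$, a subscript $\beta$ restricts the sum to $\alpha\in\beta$.

Two further series enter, neither of which depends on $\cS$. The series $\bU$ counts the zero-dimensional sheaves $M$ on $\X$ with $\cH^0(\Psi M)=0$. The series $\bG$ counts the iterated extensions of subsheaves of the sheaves $\cH^{-2}(\Psi M)$, for $M$ of length one. These live on the surfaces which $f$ contracts to points. Our main result (Theorem \ref{main}) is that, \emph{for every $\X$ and every $\cS$},
\begin{equation}\tag{R0}\label{R0}
\bU^{-1}\star\bDT(\X)\star\bU\ \sim\ \bG\star\bDT(Y)\star\bG^{-1}.
\end{equation}
The product $\star$ is that of the quantum torus. The sign $\sim$ means that, for each $\beta$, the two sides become equal after multiplication by finitely many binomials $1-\LL^{k/2}q^\delta$. Each side determines the other, and they are equal if $X$ has isolated singularities.

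If $\X$ is hard Lefschetz then $\bG=1$, and conjugation amounts to dividing by a series. We deduce (Corollary \ref{HL}) that for every $\beta$ there is an equality of rational functions
\begin{equation}\tag{R1}\label{R1}
\frac{\bDT(\X)_\beta}{M_\beta(\X)}=\frac{\bDT(Y)_\beta}{M_\beta(Y)},
\end{equation}
whose denominators involve only objects supported over points of $X$. If $c_1(\beta)$ vanishes on the contracted curves, they are products of $r$ shifted copies of the refined series $\bDT_0(\X)$ and $\bDT_{\exc}(Y)$. So \eqref{C1} holds for refined invariants. For such $\beta$, the numerical invariants of stable sheaves of rank $r$ satisfy (Corollary \ref{explicit})
\[ \frac{DT(\X)_\beta}{DT_0(\X)\big((-1)^{r-1}q\big)^r}=\frac{DT(Y)_\beta}{DT_{\exc}(Y)\big((-1)^{r-1}q\big)^r}. \]
We do not treat sheaves of rank zero, nor resolutions other than those of Situation \ref{situ1}.

\subsubsection*{A sketch of the proof}
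Up to the contribution of $\cG$, the category counted by $\bG$, one passes from $\cN_\X$ to $\cN_Y$ by moving a category $\cU$ from quotients to subobjects. This $\cU$ consists of shifted sheaves of dimension at most one on $\X$. It need not have a generating series, because it can be unbounded in a fixed class. We cut it into two halves. The half $\cU^+$ has a series in the completion natural for $\X$, and the half $\cU^-$ in the completion natural for $Y$. Let $\tau$ be the twist by an ample line bundle on $X$. The normalised series of $\cU^+$ and the inverse of the series of $\cU^-$ solve the same difference equation
\[ W=\tau(W)\star V, \]
in which $V$ belongs to both completions. The equation determines $W$ up to the relation $\sim$, and \eqref{R0} follows. This one comparison replaces the wall-by-wall re-expansion of quasi-polynomial sums in \cite{BCR}.

Several ingredients are borrowed. Pairs attached to a torsion class, and their wall-crossing identity, come from \cite{BCR}. The higher rank heart is modelled on \cite{TodaHR}. Deducing rationality from periodicity and duality follows \cite{Bri,TodaHR}. The refined wall-crossing rests on the integral identity conjectured in \cite{KS}. We use the form proved by Descombes \cite{Des}; see also \cite{Bu,KPS}.

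\subsubsection*{Structure of the paper}
Section 1 compares the sheaves on the two sides and proves the finiteness statements. Section 2 turns this comparison into identities between DT series.

\subsubsection*{Conventions}
The ground field is $\mathbb C$, and $D(-)$ is the bounded coherent derived category. A Calabi--Yau orbifold has generically trivial stabilisers, trivial canonical bundle and $H^1(\cO)=0$. A \emph{curve} is any closed subset of dimension at most one. For sets of objects $S_1,S_2$ in an abelian category, $S_1*S_2$ consists of the objects having a subobject in $S_1$ with quotient in $S_2$. We write $S^\perp=\{E:\Hom(S,E)=0\}$. A \emph{torsion class} in a noetherian abelian category is a subcategory closed under quotients and extensions.

\section{The Comparison between $\Coh(Y)$ and $\Coh(\X)$}

The orbifold enters only through a tilting bundle, so we start from that.

\begin{situ}\label{situ1}
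Let $Y$ be a smooth projective threefold with $\omega_Y\cong\cO_Y$, and $f\colon Y\to X$ a birational morphism onto a normal projective variety. Let $P$ be a vector bundle on $Y$ such that $\Lambda=Rf_*\mathcal End(P)$ is a sheaf and
\[ E\longmapsto \ul E=Rf_*(P^\vee\otimes E) \]
is an equivalence from $D(Y)$ to the bounded derived category of coherent $\Lambda$-modules. Let $\cB\subset D(Y)$ be the heart corresponding to the modules.
\end{situ}

\begin{rmk}
For an orbifold $g\colon\X\to X$ as in the introduction, choose a generating vector bundle $F$ on $\X$ \cite{OS,Kre} and put $P=\Psi(F)$. For $y\in Y$ the object $\Phi(\cO_y)$ is a zero-dimensional sheaf. So $\Ext^\bullet(P,\cO_y)$ sits in degree zero and $P$ is a vector bundle. As $\Phi$ is linear over $X$, we have $\ul E=g_*\mathcal Hom(F,\Phi E)$. Morita theory then puts us in Situation \ref{situ1}, with $\cB=\Psi(\Coh\X)$. By \cite{VdB}, the category $\Per(Y/X)$ is another example whenever $f$ has fibres of dimension at most one.
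\end{rmk}

By Grauert--Riemenschneider vanishing and duality, $X$ is Gorenstein with $\omega_X\cong\cO_X$. Fix a very ample line bundle $A$ on $X$, and use the same letter for its pullback. Put $\tau=-\otimes A$. Fix a very ample divisor $H$ on $Y$. Let $\Sigma\subset X$ be the finite set of points with two-dimensional fibre.

We write $\cH^i_Y$ and $\cH^i_\cB$ for cohomology with respect to the two hearts. The inverse of $E\mapsto\ul E$ is a derived tensor product and the fibres of $f$ have dimension at most two. Hence
\[ D_\cB^{\le0}\subset D_Y^{\le0}\subset D_\cB^{\le2},\qquad D_Y^{\ge0}\subset D_\cB^{\ge0}\subset D_Y^{\ge-2}. \]
Let $\cB_0\subset\cB_{\le1}\subset\cB$ consist of the modules supported on finite sets and on curves. For a sheaf $K$ on $Y$, the module $\cH^1_\cB(K)$ lies in $\cB_{\le1}$ and $\cH^2_\cB(K)$ is supported on $\Sigma$. If $\dim K\le1$, then $\cH^1_\cB(K)\in\cB_0$ and $\cH^2_\cB(K)=0$.

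Tilting $\cB$ at $\cB_{\le1}$ gives the heart
\[ \cA=\big\{E\in D_\cB^{[0,1]}:\ \cH^0_\cB(E)\in\cB_{\le1}^\perp,\ \cH^1_\cB(E)\in\cB_{\le1}\big\}. \]
It contains $\cC=\cB_{\le1}[-1]$ and $\cC_0=\cB_0[-1]$ as Serre subcategories. Put $\cc(E)=\cH^1_\cB(E)[-1]$. For $E\in\cA$ this is the largest quotient of $E$ in $\cC$, and $\cc$ is right exact.

Let $N$ be the numerical K-group of $Y$, let $N_0$ be the span of $\cB_0$, and put $\Gamma=N/N_0$. For a set of objects $S$ and a class $\beta$ in $\Gamma$ or $N$, we write $S_\beta$ for the objects of $S$ of that class. Define linear forms on $N$ by
\[ -\chi(\ul E\otimes A^m)=p_3(E)m^3+p_2(E)m^2+d(E)m+n(E). \]
The first three descend to $\Gamma$. On $\cC$ we have $d\ge0$, with equality exactly on $\cC_0$, where $n$ is the length. The slope $n/d$, taken to be $+\infty$ on $\cC_0$, gives Harder--Narasimhan (HN) filtrations in $\cC$ and torsion pairs $(\cC^{>a},\cC^{\le a})$. The twist $\tau$ raises slopes by one.

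\begin{defn}
An object $E\in D(Y)$ has \emph{hull} $R$ if $R$ is a reflexive sheaf on $X$ and $Rf_*E\cong R$ outside a curve. A set $\cS$ of isomorphism classes of reflexive sheaves of rank $r>0$ on $X$ is \emph{admissible} if $\mu_{\max}$ is bounded above on $\cS$ and membership of $\cS$ is a constructible condition in flat families.
\end{defn}

Fix an admissible $\cS$. Let $\cE$ be the set of objects of $\cA$ with hull in $\cS$. For $E\in\cE$ the module $\cH^0_\cB(E)$ is torsion-free. Its double dual over $\cO_X$ is again a $\Lambda$-module, which we denote by $\widehat E\in\cB$. For a torsion class $\cT\subset\cC$, put
\[ \cP(\cT)=\{E\in\cE:\ \cc(E)\in\cT,\ \Hom(\cT,E)=0\}. \]
Thus $\cN_\cB:=\cP(0)$ is the set of torsion-free modules with hull in $\cS$. Let $\cN_Y$ be the set of torsion-free sheaves on $Y$ with hull in $\cS$. The two will be related by
\begin{gather*}
\cU=\cC\cap D_Y^{\le0},\qquad \cU_0=\cU\cap\cC_0,\qquad \cU^+=\cU\cap\cC^{>0},\qquad \cU^-=\cU\cap(\cU^+)^\perp,\\
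\cL=\{K\in\Coh Y:\cH^2_\cB(K)=0\},\qquad \cG=\Coh Y\cap\cL^\perp .
\end{gather*}
Since $\cH^1_Y$ is right exact on $\cC$, the categories $\cU_0\subset\cU^+\subset\cU$ are torsion classes in $\cC$. Similarly $(\cL,\cG)$ is a torsion pair in $\Coh Y$.

All these objects are points of the algebraic stack $\fM$ of complexes on $Y$ without negative self-extensions \cite{Lie}. A set of objects is \emph{bounded} if it lies in an open substack of finite type. It is \emph{constructible} if it meets each such substack in a constructible set.

\begin{defn}\label{laurent}
For $t\in\mathbb R$ put $e_t(E)=t\,H^2\ch_1(E)-H\ch_2(E)$. A set of objects $S$ is
\begin{itemize}
\item \emph{$X$-Laurent} if $\{E\in S_\beta: n(E)\le m\}$ is bounded for all $\beta\in\Gamma$ and all $m$;
\item \emph{$Y$-Laurent} if, for each $\beta\in\Gamma$ and all sufficiently large $t$, the function $e_t$ is bounded below on $S_\beta$ and $\{E\in S_\beta: e_t(E)\le m,\ -\chi(E)\le m\}$ is bounded for all $m$.
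\end{itemize}
\end{defn}

The aim of this section is the following theorem.

\begin{thm}\label{compare}
In Situation \ref{situ1}, let $\cS$ be admissible.
\begin{enumerate}
\item[(a)] Let $\cT_1\subset\cT_2$ be torsion classes in $\cC$ and $\cW=\cT_2\cap\cT_1^\perp$. Then $\cP(\cT_1)*\cW=\cW*\cP(\cT_2)$ in $\cA$.
\item[(b)] The objects of $\cP(\cU)$ are sheaves on $Y$, and $\cP(\cU)*\cG=\cG*\cN_Y$ in $\Coh Y$.
\item[(c)] The sets $\cN_\cB$ and $\cC^{>a}$ are $X$-Laurent.
\item[(d)] The sets $\cG$, $\cU^-$ and $\cN_Y$ are $Y$-Laurent.
\item[(e)] The set $\cP(\cC^{>0})_\beta$ is bounded for each $\beta\in\Gamma$.
\end{enumerate}
In each product in (a) and (b), all morphisms from the left factor to the right factor vanish.
\end{thm}

We use the boundedness theorem of Maruyama, Simpson and Langer \cite[Theorem 4.4]{Lan}. It says that the following families on a polarised projective variety are bounded.
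\begin{itemize}
\item[(B1)] Pure sheaves with maximal slope bounded above, Hilbert polynomial fixed up to its constant term, and Euler characteristic bounded below.
\item[(B2)] Reflexive sheaves on a normal variety with maximal slope bounded above, whose Hilbert polynomial has its first two coefficients fixed and its third bounded below.
\end{itemize}
A set of $\Lambda$-modules is bounded as soon as the underlying sheaves are, because a module structure on $M$ is a point of $\Hom(M\otimes\Lambda,M)$.

\step We prove (a). Let $\cM$ be the set of $E\in\cE$ with $\cc(E)\in\cT_2$ and $\Hom(\cT_1,E)=0$. Both products lie in $\cM$, as $\cc$ is right exact. Conversely let $E\in\cM$. The preimage $E'\subset E$ of the $\cT_1$-part of $\cc(E)$ lies in $\cP(\cT_1)$, and $E/E'\in\cW$.

For the other decomposition, consider a chain $G_1\subset G_2\subset\dots\subset E$ of subobjects in $\cC$. There are exact sequences
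\[ 0\to\cH^0_\cB(E)\to\cH^0_\cB(E/G_i)\to G_i[1]\to\cH^1_\cB(E). \]
The images in $\cH^1_\cB(E)$ stabilise. The modules $\cH^0_\cB(E/G_i)$ are torsion-free and agree with $\cH^0_\cB(E)$ outside a curve. They form an increasing chain in $\widehat E$, which also stabilises. Hence the $G_i$ stabilise, and $E$ has a maximal subobject $W$ in $\cT_2$. Then $W\in\cW$ and $E/W\in\cP(\cT_2)$. The vanishing of morphisms follows from the definitions, since $\Hom(E,W)=\Hom(\cc(E),W)$ for $W\in\cC$.

\step We prove (b), after two lemmas. Let $\cK_\kappa$ consist of zero and the pure two-dimensional sheaves on $Y$ all of whose subsheaves $K$ satisfy $H\ch_2(K)\le\kappa H^2\ch_1(K)$. It is closed under subsheaves and extensions. As $A$ is nef, it is also closed under $\tau^{-1}$.

\begin{lem}\label{G}
For $M\in\cB$ we have $\cH^{-2}_Y(M)\in\cG$. Every $F\in\cG$ is an iterated extension of subsheaves of the sheaves $\cH_Y^{-2}(M)$, where $M$ runs through the finitely many simple modules supported on $\Sigma$. In particular $F$ is supported over $\Sigma$, and $\cG\subset\cK_\kappa$ for some $\kappa$.
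\end{lem}
\begin{proof}
Since $M[-2]\in D_Y^{\ge0}$, we have $\Hom(K,\cH_Y^{-2}(M))=\Hom(K,M[-2])$ for every sheaf $K$. This vanishes for $K\in\cL$.

Let $0\ne F\in\cG$. The class $\cL$ contains all $P\otimes A^{-m}$, so $f_*(P^\vee\otimes F)=0$ and $F$ is torsion. It also contains all sheaves of dimension at most one, so $F$ is pure of dimension two. As $F\notin\cL$, the module $\cH^2_\cB(F)$ has a simple quotient $M$. This gives a nonzero map $F\to M[-2]$, hence a nonzero map $F\to\cH_Y^{-2}(M)$. Its kernel lies in $\cG$ and has smaller $H^2\ch_1$. We conclude by induction.
\end{proof}

\begin{lem}\label{depth}
Let $E$ belong to $\cC$ or to $\cE$.
\begin{enumerate}
\item[(i)] If $\Hom(\cU_0,E)=0$, then $E\in D_Y^{\ge0}$ and $\cH^0_Y(E)$ has no nonzero subsheaf of dimension at most one.
\item[(ii)] If $\Hom(\cU,E)=0$, then moreover the torsion subsheaf of $\cH_Y^0(E)$ lies in $\cG$.
\end{enumerate}
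\end{lem}
\begin{proof}
Let $L\in D_Y^{\le0}\cap D_\cB^{\le1}$ have $\cH^0_\cB(L)$ and $\cH^1_\cB(L)$ in $\cB_{\le1}$. Consider the truncation triangle $L'\to L\to\cc(L)$, with $L'\in D_\cB^{\le0}\subset D_Y^{\le0}$. It shows that $\cc(L)\in\cU$. Moreover $\Hom(L',E)=\Hom(\cH^0_\cB L,\cH^0_\cB E)=0$. So every map $L\to E$ factors through $\cc(L)$.

For (i), take $L=K[j]$ with $K$ any sheaf and $j\ge1$, and then $L=K$ with $\dim K\le1$. In both cases $\cc(L)\in\cU_0$, so $\Hom(L,E)=0$. For (ii), take $L$ to be the $\cL$-part of the torsion subsheaf, which is supported over a curve in $X$.
\end{proof}

The set $\cG*\cN_Y$ consists of the sheaves with hull in $\cS$ and torsion subsheaf in $\cG$. We claim that
\begin{equation}\label{PU}
\cP(\cU)=\cL\cap(\cG*\cN_Y).
\end{equation}
An object of $\cP(\cU)$ lies in $D_Y^{\le0}\cap D_\cB^{\le1}$, so Lemma \ref{depth} gives one inclusion. Let $E$ belong to the right-hand side, and let $L$ belong to $\cB_{\le1}$ or to $\cU$. Then $L\in D_Y^{\le0}\cap D_\cB^{\le1}$. The cone of $L\to\cH^0_Y(L)$ lies in $D_Y^{\le-2}\subset D_\cB^{\le0}$, so $\cH_Y^0(L)$ is a torsion sheaf in $\cL$. Therefore $\Hom(L,E)=\Hom(\cH_Y^0L,E)=0$. This shows that $E\in\cA\cap\cU^\perp$. Finally $\cc(E)$ is the cone of $\cH^0_\cB(E)\to E$, so it lies in $\cU$. This proves \eqref{PU}.

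Now (b) follows. The $\cL$-part of a sheaf in $\cG*\cN_Y$ lies in $\cP(\cU)$ by \eqref{PU}, with quotient in $\cG$. Conversely a sheaf in $\cP(\cU)*\cG$ has its torsion in $\cG$, because $\cG$ is closed under subsheaves and extensions. There are no nonzero maps from $\cL$ to $\cG$, or from $\cG$ to $\cN_Y$.

\step We prove (c). Let $\Delta\subset\Gamma$ be the monoid of classes of objects of $\cC$, and $\Gamma_\cS\subset\Gamma$ the set of classes of objects of $\cE$. By Step 2, the objects of $\cG$ have class zero in $\Gamma$ and those of $\cN_Y$ have class in $\Gamma_\cS$.

\begin{lem}\label{finite}
\begin{enumerate}
\item[(i)] The semistable objects of $\cC$ with given $d$ and $n$ are bounded. For each $m$, only finitely many $\gamma\in\Delta$ have $d(\gamma)\le m$.
\item[(ii)] Let $E$ vary in $\cE$ with $p_2(E)$ fixed and $d(E)$ bounded above. Then $\widehat E$ stays in a bounded set, and $E$ and $\cc(E)$ have finitely many classes in $\Gamma$.
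\end{enumerate}
\end{lem}
\begin{proof}
Choose $k$ such that $\Lambda\otimes A^k$ and $f_*P\otimes A^k$ are globally generated.

(i) The case $d=0$ is clear. Otherwise consider the HN filtration of the sheaf underlying a semistable module. If two consecutive slopes differed by more than $k$, the corresponding step would be a submodule, and would destabilise. So the maximal slope is bounded and (B1) applies. Next, $\tau$ preserves classes in $\Delta$. Hence $\Delta$ is generated by the classes of semistable objects of slope in $(-1,0]$, and these are finite in number for each value of $d$.

(ii) If $E$ has hull $R$, then $\ul{\widehat E}$ agrees with $P^\vee\otimes R$ outside a curve. So it embeds in a sum of copies of $R\otimes A^k$, and its maximal slope is bounded above on all of $\cE$. In $N$ we have
\[ [E]=[\widehat E]+\big[(\widehat E/\cH^0_\cB E)[-1]\big]+[\cc(E)], \]
and the last two objects lie in $\cC$. Thus $d(\widehat E)\le d(E)$, and (B2) bounds $\widehat E$. The last two objects then have bounded $d$, and (i) applies.
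\end{proof}

The bound on maximal slopes in this proof, with (B1), shows that $\cN_\cB$ is $X$-Laurent. An object of $\cC^{>a}$ with $d$ fixed has at most $d+1$ HN factors, each satisfying $n\ge ad$. An upper bound on the total value of $n$ leaves finitely many values of $(d,n)$ for the factors. So $\cC^{>a}$ is $X$-Laurent too.

\begin{rmk}\label{products}
Let $S_1,S_2$ lie in a common heart, one with classes in $\Delta$ and the other with classes in $\Delta$ or in $\Gamma_\cS$. If both are Laurent of the same kind, then so is $S_1*S_2$, and each class in $N$ comes from finitely many pairs of classes of $S_1$ and $S_2$.

Indeed, by Lemma \ref{finite} a class $\beta\in\Gamma$ has finitely many relevant decompositions $\beta_1+\beta_2$. Fix one. In the $X$-Laurent case $n$ is bounded below on each factor, so an upper bound on the sum gives upper bounds on both terms. In the $Y$-Laurent case, argue in this way first with $e_t$ and then with $-\chi$.
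\end{rmk}

\step We prove (d) for $\cG$ and $\cU^-$. For $t\ge\kappa+1$, a nonzero $K\in\cK_\kappa$ satisfies
\begin{equation}\label{positive}
e_t(K)\ge H^2\ch_1(K)\ge1 .
\end{equation}
An upper bound on $e_t$ therefore leaves finitely many values of $H^2\ch_1$ and $H\ch_2$. By (B1) the set $\cK_\kappa$ is $Y$-Laurent, and hence so is $\cG$. The objects of $\cU^-$ are sheaves, by Lemma \ref{depth}(i). So the next lemma shows that $\cU^-$ is $Y$-Laurent.

\begin{lem}
For each $m$ there is $\kappa$ such that $\cH^0_Y(G)\in\cK_\kappa$ for all $G\in\cC\cap(\cU^+)^\perp$ with $d(G)\le m$.
\end{lem}
\begin{proof}
If $G$ is semistable of slope in $(-1,0]$, then $\cH^0_Y(G)$ is zero or pure of dimension two, by Lemma \ref{depth}(i). For $d(G)\le m$ these sheaves are bounded. Choose $\kappa$ such that $\cK_\kappa$ contains them and contains $\cG$. The functor $\cH^0_Y$ is left exact on triangles in $D_Y^{\ge0}$. Using $\tau^{-1}$ and HN filtrations, we get $\cH^0_Y(G)\in\cK_\kappa$ for all $G\in\cC^{\le0}$ with $d(G)\le m$.

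For general $G$ we argue by induction on $d(G)$. Let $U$ be the $\cU$-part of $G$, and $U'$ the $\cC^{>0}$-part of $U$. The objects $U'$, $U/U'$ and $G/U$ lie in $D_Y^{\ge0}$ by Lemma \ref{depth}(i), so it suffices to treat each of them. We have $\cH^0_Y(G/U)\in\cG$ by Lemma \ref{depth}(ii), and $U/U'\in\cC^{\le0}$. If $U=0$ we are done. Otherwise $U\notin\cU^+$, so $U/U'\neq0$ and $d(U')<d(G)$. As $U'\subset G$ lies in $(\cU^+)^\perp$, induction applies.
\end{proof}

\step We prove (d) for $\cN_Y$. Fix $\beta\in\Gamma$ and let $E\in\cN_{Y,\beta}$. All constants below are independent of $E$. For rational $s\in[0,1]$ put
\[ \lambda_s=(1-s)A+sH,\qquad \mu_s=\frac{\lambda_sH\ch_1}{\operatorname{rk}},\qquad w(s)=\max\{\mu_{s,\max}(E),\,-\mu_{s,\min}(E)\}. \]

We first bound $w(0)$. By (b) there is $E'\subset E$ with $E'\in\cP(\cU)$ and $E/E'\in\cG$. Put $T=\cH^0_\cB(E')$, and let $E_1$ be the image of $\cH^0_Y(T)\to E'$. This map and the map $\cH^0_Y(T)\to\cH^0_Y(\widehat{E'})$ are generically isomorphisms. So $E_1$ embeds in $\cH^0_Y(\widehat{E'})$ modulo torsion. By Lemma \ref{finite}(ii), $\mu_{0,\max}(E_1)$ is bounded above.

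The form $AH\ch_1$ vanishes on objects supported over finitely many points of $X$, so it descends to $\Gamma$. We have $E'/E_1=\cH^0_Y(\cc(E'))$. The sheaves $\cH^{-1}_Y(\cc(E'))$ and $E/E'$ are supported over $\Sigma$, by Lemma \ref{G}. Hence
\[ AH\ch_1(E/E_1)=AH\ch_1(\cc(E')), \]
which takes finitely many values by Lemma \ref{finite}(ii). The degree of a subsheaf $K\subset E$ exceeds that of $K\cap E_1$ by at most this number. So $\mu_{0,\max}(E)$ is bounded above. Since $\mu_0(E)$ is fixed, $w(0)$ is bounded.

Now fix a Euclidean norm on $N^1(Y)_{\mathbb R}$. The quadratic form $\xi^2H$ is nondegenerate with exactly one positive direction, and $\lambda_s^2H>0$ on $[0,1]$. By compactness there are $C,\epsilon>0$ with
\[ \xi^2H\le C(\xi\lambda_sH)^2-\epsilon\|\xi\|^2\quad\text{for all $\xi$ and $s$.} \]
Let the HN factors of $E$ for $\mu_s$ have ranks $r_i$ and first Chern classes $r_i\xi_i$. Bogomolov's inequality $(\ch_1^2-2\operatorname{rk}\ch_2)H\ge0$ holds for $\mu_s$-semistable sheaves, including the nef case $s=0$ \cite[Theorem 3.2]{Lan}. It gives
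\begin{equation}\label{bog}
2H\ch_2(E)\le\sum_i r_i\,\xi_i^2H\le Cr\,w(s)^2-\epsilon\sum_ir_i\|\xi_i\|^2 .
\end{equation}
At $s=0$ this yields $H\ch_2(E)\le C'-\epsilon'\|\ch_1(E)\|^2$ with $\epsilon'>0$. So every $e_t$ is bounded below on $\cN_{Y,\beta}$, and the condition $e_t(E)\le m$ leaves finitely many values of $\ch_1(E)$ and $H\ch_2(E)$.

Impose this condition. Then \eqref{bog} gives $\|\xi_i\|\le C_1(1+w(s))$ for every $s$. Evaluating $\mu_{s'}$ on the first and last HN factors for $\mu_s$, we find
\[ w(s)\le w(s')+C_2\,|s-s'|\,(1+w(s)). \]
Thus $1+w(s)\le2(1+w(s'))$ when $|s-s'|\le1/(2C_2)$. A fixed number of such steps bounds $w(1)$ in terms of $w(0)$. Now (B1), for the polarisation $H$, completes the proof of (d).

\step We prove (e). The set $\cP(\cC^{>0})\subset\cN_\cB*\cC^{>0}$ is $X$-Laurent, so we must bound $n$ from above on $\cP(\cC^{>0})_\beta$. By (a) we have $\cP(\cC^{>0})\subset\cC^{\le0}*\cP(\cC)$, and $n\le0$ on $\cC^{\le0}$. By Lemma \ref{finite} it is enough to bound $n(E)$ from above for $E\in\cP(\cC)$ of fixed class in $\Gamma$.

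Let $K$ be a sheaf on $X$ of dimension at most one. The complex $K\otimes^L\Lambda$ has cohomology in $\cB_{\le1}$, in nonpositive degrees. Since $\Hom(\cB_{\le1},E)=\Hom(\cC,E)=0$, adjunction gives
\begin{equation}\label{van}
\Hom_X(K[-i],\ul E)=0\qquad(i\le1).
\end{equation}
Let $\DD=R\mathcal Hom_X(-,\cO_X)$ and $F=\DD\ul E$. The duality $\DD$ places zero-dimensional sheaves in degree three and pure one-dimensional sheaves in degree two. Dualising the truncation triangle of $\ul E$, we see that $F$ lies in nonnegative degrees and that $\cH^0(F)$ embeds in the dual of $\ul{\widehat E}$.

By \eqref{van}, $\Hom(F,\cO_x[-j])=0$ for all points $x$ and all $j\ge2$. So $F$ lies in degrees $0$ and $1$. Also by \eqref{van}, $\Hom(F,K[-1])=0$ for $K$ pure of dimension one. So $\cH^1(F)$ is zero-dimensional. Serre duality now gives
\[ n(E)=\chi(F)\le\chi(\cH^0(F)). \]
The sheaf $\cH^0(F)$ is torsion-free, its maximal slope is bounded above by Lemma \ref{finite}(ii), and its Hilbert polynomial is fixed up to a constant. By (B1) its Euler characteristic is bounded above. This finishes the proof of Theorem \ref{compare}.\qed

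\begin{rmk}
The sets we shall count are constructible. For $\cN_\cB$, $\cN_Y$, $\cC_0$, $\cC^{>a}$, $\cU$ and $\cL$ this holds because, after stratifying the base of a family, cohomology, double duals and HN filtrations commute with restriction to fibres. By Chevalley's theorem, the products in Remark \ref{products} preserve constructibility. Lemma \ref{G} then handles $\cG$, since in a given class it involves finitely many Quot schemes and extensions. Formula \eqref{PU} handles $\cP(\cU)$.

Let $\cT,\cT'$ be constructible $X$-Laurent torsion classes, and let $S$ be $\cT'$ or $\cN_\cB*\cT'$. Then $S\cap\cT^\perp$ is the complement in $S$ of $(\cT\setminus0)*S$, so it is constructible. This covers $\cP(\cT)$ and $\cT'\cap\cT^\perp$. It also covers $\cU^-$, since any bounded subset of $\cU$ lies in some $\tau^{-k}\cU^+$.
\end{rmk}

\section{The Formula for Refined DT Invariants}

Refined invariants depend on one more choice.

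\begin{situ}\label{situ2}
In Situation \ref{situ1}, fix an admissible set $\cS$, a volume form on $Y$, and orientation data on the stack of all objects of $D(Y)$. Choose $A$ to be the eighth power of a very ample line bundle $A_1$ on $X$.
\end{situ}

Orientation data is a square root of the determinant of the cotangent complex, compatible with direct sums. It exists by \cite{JU}, and any choice will do. On an orbifold we use the orientation data transported by $\Phi$.

\subsection*{Reminder}
The stack $\fM$ has a $(-1)$-shifted symplectic enhancement \cite{BD}. With the orientation, this gives a sheaf of vanishing cycles $\varphi$ on $\fM$ \cite{BBDJS,BBBJ}, which is a monodromic mixed Hodge module \cite{Des}. Let $\Bbbk$ be the Grothendieck ring of monodromic mixed Hodge structures, completed in the direction of $\LL^{-1/2}$. The uncompleted ring embeds in $\Bbbk$, and $\LL^{1/2}$ has Euler characteristic $-1$. The refined identities below hold equally for the monodromic Nori motives of \cite{Des}.

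For a constructible set $S$ which is bounded in each class $\alpha\in N$, put
\[ I(S)=\sum_{\alpha\in N}\big[H_c^\bullet(S_\alpha,\varphi)\big]\,q^{-\alpha}, \]
where the coefficient is computed by dividing $S_\alpha$ into locally closed substacks. Besides the ordinary product of monomials we use
\[ q^\alpha\star q^{\alpha'}=\LL^{\chi(\alpha,\alpha')/2}q^{\alpha+\alpha'}. \]
We say that the term $q^{-\alpha}$ has class $\alpha$. For $\beta\in\Gamma$, the terms of a series $u$ with class in $\beta$ form its part $u_\beta$ of \emph{degree} $\beta$. A series is $X$-Laurent or $Y$-Laurent if the classes of its nonzero terms satisfy Definition \ref{laurent}, with ``finite'' in place of ``bounded''. As in Remark \ref{products}, the Laurent series of one kind with degrees in $\Delta$ form a ring under $\star$. Those with degrees in $\Gamma_\cS$ form a bimodule over it. Every coefficient of a product is a finite sum.

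The result we need from \cite[Theorem 1.2]{Des} is the following. Take an oriented $(-1)$-shifted symplectic stack which is quasi-separated and locally of finite type, with affine stabilisers. Let $p$ and $\eta$ be the maps from its stack of filtered points to its stack of graded points and to the stack itself. Then
\begin{equation}\label{integral}
p_!\eta^*\varphi\cong\LL^{\mathrm{Ind}/2}\otimes\varphi_{\mathrm{Grad}},
\end{equation}
where $\mathrm{Ind}$ is the signed count of positive weights in the tangent complex.

\begin{prop}\label{mult}
Let $S_1,S_2$ be constructible sets as in Remark \ref{products}, Laurent of the same kind, with $\Hom(S_1,S_2)=0$. Then $I(S_1*S_2)=I(S_1)\star I(S_2)$.
\end{prop}
\begin{proof}
Apply \eqref{integral} to $\fM$ and to two-step filtrations $E_1\to E\to E_2$. Here $\mathrm{Ind}=-\chi(E_2,E_1)=\chi(E_1,E_2)$. By Thom--Sebastiani and the compatibility of the orientation with direct sums, $\varphi_{\mathrm{Grad}}=\varphi\boxtimes\varphi$. Restrict to $S_1\times S_2$ and take compactly supported cohomology. Since $\Hom(S_1,S_2)=0$, an object of $S_1*S_2$ has a unique filtration of this type. So $\eta\colon p^{-1}(S_1\times S_2)\to S_1*S_2$ is bijective on points and on stabilisers, and does not change the class in $\Bbbk$.
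\end{proof}

A twist by a line bundle might change the orientation data. The next lemma explains our choice of $A$. Put $\tau(q^\alpha)=q^{\tau\alpha}$; this respects $\star$.

\begin{lem}\label{twist}
We have $\tau^*\varphi\cong\varphi$. Hence $I(\tau S)=\tau I(S)$.
\end{lem}
\begin{proof}
The symplectic form is built from the category of perfect complexes and the class of the volume form in $HC_3^-(Y)=H^0(Y,\omega_Y)$ \cite{BD}. Twisting by a line bundle fixes this class. It remains to compare orientations.

Let $o$ be the orientation data and $\tau_1=-\otimes A_1$. Then $\tau_1^*o$ is also orientation data. So it differs from $o$ by a class $\ell\in H^1(-,\mu_2)$ on the stack of all complexes, and $\ell$ is additive under direct sums. For a vector bundle $F$ on $Y$, let $\ell_F$ be the pullback of $\ell$ under $-\otimes F$. Then $\ell_{F\oplus F'}=\ell_F+\ell_{F'}$. An extension degenerates to the direct sum along $\mathbb A^1$, and $H^1(-,\mu_2)$ is $\mathbb A^1$-invariant. Hence $F\mapsto\ell_F$ factors through $K_0(Y)/2$. In this ring
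\[ 1+[A_1]+\dots+[A_1]^7=(1-[A_1])^7=0, \]
because $\dim Y=3$. The left-hand side maps to the difference between $\tau^*o$ and $o$.
\end{proof}

The twist $\tau$ is trivial on $N_0$. So for $\gamma\in\Delta$ the class $\delta_\gamma=\alpha-\tau\alpha$ does not depend on $\alpha\in\gamma$, and $\tau u=q^{\delta_\gamma}u$ for every series $u$ of degree $\gamma$. If $\alpha=[M[-1]]$, then $\delta_\gamma$ is the class of the cokernel of $M\to M\otimes A$ for a general section of $A$. This module has length $d(\gamma)$. Thus $\delta_\gamma\in N_0$, and $\delta_\gamma\ne0$ for $\gamma\neq0$. For all $\delta\in N_0$,
\begin{equation}\label{central}
\chi(\delta_\gamma,\delta)=\chi(\alpha,\delta-\tau^{-1}\delta)=0 .
\end{equation}

\begin{defn}
Let $\cD$ be the set of finite products of binomials $1-\LL^{k/2}q^{\delta_\gamma}$, with $k\in\mathbb Z$ and $0\ne\gamma\in\Delta$. Let $u$ be $X$-Laurent and $v$ be $Y$-Laurent. We write $u\sim v$ if for each $\beta$ there is $h\in\cD$ with $hu_\beta=hv_\beta$, for the ordinary product. We call $u$ \emph{rational} if for each $\beta$ there is $h\in\cD$ such that $hu_\beta$ is a Laurent polynomial.
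\end{defn}

\begin{lem}\label{sim}
Multiplication by $h\in\cD$ is injective on Laurent series of either kind. The relation $\sim$ and rationality are preserved by sums and $\star$-products. They are preserved by inverting series with degrees in $\Delta$ whose part of degree zero is $1$.
\end{lem}
\begin{proof}
If a binomial kills a series, the support of that series is invariant under translation by $\pm\delta_\gamma$. Neither Laurent condition allows this for a nonempty support.

By \eqref{central}, the pairing of $\delta_\gamma$ with a class depends only on its image in $\Gamma$. So for any two degrees and any $h,h'\in\cD$ there is $h''\in\cD$ such that
\[ (hu)\star(h'u')=h''(u\star u') \]
for all Laurent series $u,u'$ of those degrees and of the same kind. It is obtained from $hh'$ by changing the powers of $\LL$. If $hu=hv$ and $h'u'=h'v'$, then $(hu)\star(h'u')$ and $(hv)\star(h'v')$ are given by the same finite sums. Therefore $h''(u\star u')=h''(v\star v')$. The same formula handles rationality. For sums, take a common denominator. Finally, if $u_0=1$ then each homogeneous part of $u^{-1}$ is a finite sum of products of homogeneous parts of $u$.
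\end{proof}

We now define
\begin{gather*}
\bDT(\cB)=(\LL^{1/2}-\LL^{-1/2})\,I(\cN_\cB),\qquad \bDT(Y)=(\LL^{1/2}-\LL^{-1/2})\,I(\cN_Y),\\
\bU=I(\cU_0),\qquad \bC=I(\cC_0),\qquad \bG=I(\cG).
\end{gather*}
For an orbifold, $\bDT(\cB)$ is the series $\bDT(\X)$ of the introduction. The series $\bU$ and $\bC$ have $X$-Laurent inverses, as their nonconstant terms have $n\ge1$. The series $\bG$ has a $Y$-Laurent inverse, by \eqref{positive}.

\begin{thm}\label{main}
In Situation \ref{situ2} we have
\[ \bU^{-1}\star\bDT(\cB)\star\bU\ \sim\ \bG\star\bDT(Y)\star\bG^{-1}, \]
with equality if $f$ is an isomorphism outside finitely many points of $X$. Moreover $\bC^{-1}\star\bDT(\cB)\star\bC$ is rational. In particular \eqref{R0} holds for every projective Calabi--Yau orbifold of dimension three.
\end{thm}
\begin{proof}
By Theorem \ref{compare} and Remark \ref{products}, the set $\cP(\cU)\subset\cG*\cN_Y$ is $Y$-Laurent. The set $\cP(\cU^+)$ lies in both $\cN_\cB*\cU^+$ and $\cU^-*\cP(\cU)$. So $Z=I(\cP(\cU^+))$ is Laurent of both kinds. Apply Proposition \ref{mult} to Theorem \ref{compare}(a), for $0\subset\cU^+$ and for $\cU^+\subset\cU$, and to Theorem \ref{compare}(b). We get
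\begin{align*}
I(\cN_\cB)\star I(\cU^+)&=I(\cU^+)\star Z,\\
Z\star I(\cU^-)&=I(\cU^-)\star I(\cP(\cU)),\\
I(\cP(\cU))\star\bG&=\bG\star I(\cN_Y).
\end{align*}
The first is an identity of $X$-Laurent series, and the other two of $Y$-Laurent series. Put $W^+=\bU^{-1}\star I(\cU^+)$ and $W^-=I(\cU^-)^{-1}$. Both equal $1$ in degree zero, and
\begin{equation}\label{two}
\begin{aligned}
\bU^{-1}\star I(\cN_\cB)\star\bU&=W^+\star Z\star(W^+)^{-1},\\
\bG\star I(\cN_Y)\star\bG^{-1}&=W^-\star Z\star(W^-)^{-1}.
\end{aligned}
\end{equation}
By Lemma \ref{sim} it suffices to show that $W^+\sim W^-$.

We have $\tau\cU=\cU$ and $\tau\cU^+\subset\cU^+$. Let $\cV=\cU^+\cap(\tau\cU^+)^\perp$. Taking torsion parts gives
\[ \cU^+=\tau\cU^+*\cV,\qquad \tau\cU^-=\cV*\cU^-, \]
with no nonzero maps from left factors to right factors. The set $\tau\cU^-$ is $Y$-Laurent, since in each degree $\tau$ translates classes by a constant. So $V=I(\cV)$ is Laurent of both kinds, and $V_0=1$. Proposition \ref{mult} and Lemma \ref{twist} give $I(\cU^+)=\tau I(\cU^+)\star V$ and $\tau I(\cU^-)=V\star I(\cU^-)$. As $\tau\bU=\bU$, these say that $W^\pm=\tau(W^\pm)\star V$. In degree $\gamma\ne0$ this reads
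\begin{equation}\label{recursion}
(1-q^{\delta_\gamma})\,W^\pm_\gamma=\sum_{\substack{\gamma'+\gamma''=\gamma\\ \gamma''\ne0}}\big(q^{\delta_{\gamma'}}W^\pm_{\gamma'}\big)\star V_{\gamma''}.
\end{equation}
The sum is finite and has $d(\gamma')<d(\gamma)$. Induction on $d(\gamma)$ and Lemma \ref{sim} give $W^+\sim W^-$.

If $f$ is an isomorphism outside finitely many points, then $\cU=\cU_0$. So $W^\pm=1$, and \eqref{two} gives equality.

For rationality, replace $\cU^+$ by $\cC^{>0}$ and put $W=\bC^{-1}\star I(\cC^{>0})$. As before,
\[ \bC^{-1}\star I(\cN_\cB)\star\bC=W\star I(\cP(\cC^{>0}))\star W^{-1}. \]
The series $W$ satisfies \eqref{recursion} with $V=I(\cC^{>0}\cap\cC^{\le1})$. This $V$ is a Laurent polynomial in each degree, by Lemma \ref{finite}(i), so $W$ is rational. The middle factor is a Laurent polynomial in each degree, by Theorem \ref{compare}(e). We conclude by Lemma \ref{sim}.
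\end{proof}

\begin{rmk}
Fix a slope, and let $\cN^r$ denote the slope semistable sheaves of that slope and of rank $r$, on either side. Their generalised DT invariants are, up to normalisation, the coefficients of $\log_\star\big(1+\sum_{r}I(\cN^r)\big)$. By Lemma \ref{finite}(ii), each homogeneous part of this logarithm is a finite rational combination of products of homogeneous parts of the $I(\cN^r)$. Conjugation is multiplicative, so Theorem \ref{main} holds for the logarithms too.
\end{rmk}

From now on $\X$ is a hard Lefschetz orbifold. Then $\Sigma$ is empty and $\bG=1$, and $\cB={}^0\!\Per(Y/X)$ by \cite[Theorem 1.4]{Cal}. Let $\cQ=\cC_0\cap\cU^\perp$ and $\bQ=I(\cQ)$. By Lemma \ref{depth}, $\cQ$ consists of the objects $K[-1]$ with $K\in\cB_0\cap\Coh Y$. These $K$ are the sheaves supported over finitely many points of $X$ with $R^1f_*K=0$, which appear in \cite{BS}.

Classes in $N_0$ are now supported on curves in $Y$, so the Euler form vanishes on $N_0\times N_0$. For $\beta\in\Gamma$ and $\delta\in N_0$ we may therefore put $\sigma_\beta(q^\delta)=\LL^{\chi(\beta,\delta)/2}q^\delta$. Define
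\[ M_\beta(\X)=\frac{\sigma_\beta(\bC)}{\sigma_{-\beta}(\bC)},\qquad M_\beta(Y)=\frac{\sigma_\beta(\bQ)}{\sigma_{-\beta}(\bQ)}. \]

\begin{cor}\label{HL}
Let $\X$ be hard Lefschetz and $\cS$ admissible. For every $\beta\in\Gamma$ there is $h\in\cD$ such that
\[ h\,\frac{\bDT(\X)_\beta}{M_\beta(\X)}=h\,\frac{\bDT(Y)_\beta}{M_\beta(Y)}, \]
and both sides are Laurent polynomials. That is, the two quotients are the $X$-Laurent and the $Y$-Laurent expansion of one rational function.
\end{cor}
\begin{proof}
For $0\ne K[-1]\in\cQ$, the integers $e_t(K[-1])=H\ch_2(K)$ and $-\chi(K[-1])=h^0(K)$ are nonnegative and not both zero. Upper bounds on them leave finitely many classes in $N$, and $\cC_0$ is bounded in each class. So $\bQ$, and the geometric series for its inverse, are Laurent of both kinds. We also have $\cC_0=\cU_0*\cQ$, hence $\bC=\bU\star\bQ$. Conjugating Theorem \ref{main} by $\bQ$ gives
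\[ \bC^{-1}\star\bDT(\X)\star\bC\ \sim\ \bQ^{-1}\star\bDT(Y)\star\bQ, \]
and the left side is rational. For $u$ of degree zero and $v$ of degree $\beta$, we have $u\star v=\sigma_\beta(u)v$ and $v\star u=\sigma_{-\beta}(u)v$. The claim follows.
\end{proof}

It remains to express the denominators through rank one invariants. Take $\cS=\{\cO_X\}$. Then $\cN_\X$ consists of the ideal sheaves of substacks of dimension at most one. The set $\cN_Y$ consists of the sheaves $I_Z(D)$ with $\dim Z\le1$ and $D$ an exceptional divisor. If $\ch_1=0$ then $D=0$, by the negativity lemma. We define $\bDT_0(\X)$ and $\bDT_{\exc}(Y)$ as the parts of degree $[\cO]$ of the two series, multiplied by $q^{[\cO]}$. They count zero-dimensional substacks of $\X$ and contracted subschemes of $Y$. For a series $u$ of degree zero, $u(\lambda q)$ denotes the substitution $q^\delta\mapsto\lambda^{\chi(\cO,\delta)}q^\delta$.

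\begin{cor}\label{explicit}
Let $\X$ be hard Lefschetz and $\cS$ admissible of rank $r$. Let $\beta$ have rank $r$, with $c_1(\beta)\cdot C=0$ for every curve $C\subset Y$ contracted by $f$. Then, as rational functions,
\[ \frac{\bDT(\X)_\beta}{\prod_{i=1}^r\bDT_0(\X)\big(\LL^{(r+1-2i)/2}q\big)}=\frac{\bDT(Y)_\beta}{\prod_{i=1}^r\bDT_{\exc}(Y)\big(\LL^{(r+1-2i)/2}q\big)}. \]
If $\cS$ consists of slope stable sheaves, the series of Behrend-weighted Euler characteristics satisfy, as rational functions,
\[ \frac{DT(\X)_\beta}{DT_0(\X)\big((-1)^{r-1}q\big)^r}=\frac{DT(Y)_\beta}{DT_{\exc}(Y)\big((-1)^{r-1}q\big)^r}. \]
\end{cor}
\begin{proof}
First take $\cS=\{\cO_X\}$, and let $E\in\cP(\cC_0)$ have the class of $\cO$ in $\Gamma$. Then $\cH^0_\cB(E)$ is the ideal $I_Z$ of a zero-dimensional substack of $\X$. The composite $\cO_Z[-1]\to I_Z\to E$ is injective in $\cA$, so $Z$ is empty. For a zero-dimensional sheaf $M$ we have $\Ext^2(M,\cO_\X)=H^1(M)^\vee=0$. So $E=\cO_\X\oplus\cc(E)$, which forces $E=\cO_\X$.

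Theorem \ref{compare}(a), for $0\subset\cC_0$, now gives $\bDT(\X)_{[\cO]}/M_{[\cO]}(\X)=q^{-[\cO]}$. By Corollary \ref{HL} and the injectivity in Lemma \ref{sim}, the same holds on $Y$. Hence
\[ M_{[\cO]}(\X)=\bDT_0(\X),\qquad M_{[\cO]}(Y)=\bDT_{\exc}(Y). \]

For $\beta$ as in the statement, Riemann--Roch gives $\chi(\beta,\delta)=r\chi(\cO,\delta)$ on $N_0$. So $\sigma_\beta=\sigma^r$, where $\sigma=\sigma_{[\cO]}$. The product $\prod_{i=1}^r\sigma^{r+1-2i}(M_{[\cO]})$ telescopes to $M_\beta$, on either side. This proves the first formula.

A torsion-free sheaf with stable hull is simple. Over simple objects $\fM$ is a $\mathbb G_m$-gerbe over an algebraic space, and the factor $\LL^{1/2}-\LL^{-1/2}$ cancels the contribution of the gerbe. So all coefficients in the first formula lie in the uncompleted Grothendieck ring. Their Euler characteristics are the Behrend-weighted counts \cite{BBDJS}. Under this specialisation $h$ becomes a nonzero product of binomials $1\pm q^{\delta_\gamma}$, and the second formula follows.
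\end{proof}

For $\cS=\{\cO_X\}$ and $c_1(\beta)=0$, the first formula is the refined form of \eqref{C1} and the second is the theorem of \cite{BCR}.

\end{document}
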